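\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bu}{\mathbf u}
\newcommand{\bz}{\mathbf z}
\newcommand{\bh}{\mathbf h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fsl}{\mathfrak{sl}_2}
\newcommand{\Su}{\mathsf u}
\newcommand{\Sa}{\mathsf a}
\newcommand{\Sv}{\mathsf v}
\newcommand{\Sbb}{\mathsf b}
\newcommand{\Sc}{\mathsf c}
\newcommand{\SU}{\mathsf U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
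\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\mix}[1]{[\![#1]\!]}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Bx}{Box}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title[The time change dichotomy]{The time change dichotomy for unipotent flows on arbitrary Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify ergodic unipotent flows on finite volume quotients of arbitrary connected Lie groups up to time change. There are two mutually exclusive cases.
\begin{enumerate}
\item The generator lies in the sum of the radical and an ideal that is zero or $\fsl(\R)$. Then the flow is loosely Kronecker.
\item Otherwise, every Kakutani factor map onto the flow from an ergodic unipotent flow becomes an ordinary factor map after a translation along orbits and a constant rescaling of time.
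\end{enumerate}
Earlier results required both generators to lie in $\fsl$-subalgebras. The rigidity in (2) also holds when the source is the horocycle flow of any ergodic probability preserving action of $\SL_2(\R)$.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected Lie group of dimension at least two, $\Gamma<G$ a lattice, and $m$ the invariant probability measure on $G/\Gamma$. If $\ad\bu$ is nilpotent, left translation by $u_t=\exp(t\bu)$ is a \textbf{unipotent flow}. All unipotent flows below are assumed ergodic. Such a flow determines the data from which it is built. Extending Ratner's theorem on horocycle flows \cite{R82}, Witte Morris \cite{W} showed that when $G_i$ acts faithfully on $G_i/\Gamma_i$, a measurable isomorphism of unipotent flows agrees a.e.\ with a map $g\Gamma_1\mapsto C\Phi(g)\Gamma_2$, where $\Phi$ is an isomorphism of Lie groups.

We study what remains of this when the speed along orbits may vary. A measurable map $\psi$ between ergodic flows $(X,\mu,T_t)$ and $(Y,\nu,S_t)$ is a \textbf{Kakutani factor map} if, for some positive $\alpha\in L^1(\mu)$,
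\[
\psi(T_tx)=S_{\tau(x,t)}\psi(x),\qquad \tau(x,t)=\int_0^t\alpha(T_sx)\,ds,
\]
and $\psi$ sends the normalization of $\alpha\mu$ to $\nu$. If $\psi$ is invertible, it is a \textbf{Kakutani equivalence}. The maps $x\mapsto S_{w(x)}\psi(x)$, with $w$ measurable, are \textbf{cohomologous} to $\psi$. A flow is \textbf{loosely Kronecker} if it is Kakutani equivalent to an irrational linear flow on the two-torus.

\begin{Definition}
An element $\bu\in\fg$ is \textbf{split} if $\bu\in\fh+\operatorname{rad}\fg$ for an ideal $\fh$ of $\fg$ that is zero or isomorphic to $\fsl(\R)$.
\end{Definition}

\begin{Theorem}\label{thm:main}
For $i=1,2$, let $u^{(i)}_t=\exp(t\bu_i)$ be an ergodic unipotent flow on $G_i/\Gamma_i$, where $G_i$ is any connected Lie group of dimension at least two.
\begin{enumerate}
\item[(A1)] If $\bu_2$ is split, then $u^{(2)}_t$ is loosely Kronecker.
\item[(A2)] If $\bu_2$ is not split, then every Kakutani factor map $G_1/\Gamma_1\to G_2/\Gamma_2$ is cohomologous to a measure preserving map $\phi$ with
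\[
\phi(u^{(1)}_tx)=u^{(2)}_{vt}\phi(x),\qquad v=\textstyle\int\alpha\,dm_1 .
\]
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{cor:class}
A unipotent flow is loosely Kronecker if and only if its generator is split. Suppose that $G_i$ acts faithfully on $G_i/\Gamma_i$. Then the two flows are Kakutani equivalent if and only if either both generators are split, or there are an isomorphism $\Phi:G_1\to G_2$, an element $C\in G_2$ and $v>0$ with $\Phi(\Gamma_1)=\Gamma_2$ and $\Phi(u^{(1)}_t)=C^{-1}u^{(2)}_{vt}C$.
\end{Corollary}

Ratner proved that horocycle flows are loosely Kronecker \cite{R78} and that their Cartesian squares are not \cite{R79}. Kanigowski, Vinhage and Wei \cite{KVW} determined the loosely Kronecker unipotent flows on semisimple quotients. Rigidity of time changes with some regularity was studied in \cite{R86,T,AFR}. For measurable time changes, the dichotomy was discovered by Lindenstrauss and Wei \cite{LW1,LW2}, who proved it for linear semisimple groups without compact factors.

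The closest earlier work is that of Nguyen and Wei \cite{NW}. They prove Theorem~\ref{thm:main}, including factor maps, for linear algebraic groups when \emph{each $\bu_i$ lies in a subalgebra isomorphic to $\fsl(\R)$}. That hypothesis supplies the renormalization on which \cite{LW2} and \cite{NW} rest. It fails for the product of any unipotent flow with a circle rotation. As noted in \cite{NW}, it also fails for the generator $\bu'$ below, whose flow occurs in the study of gaps in $\sqrt n \bmod 1$ \cite{EM}.

\begin{Corollary}\label{cor:EM}
On $(\SL_2(\R)\ltimes\R^2)/(\SL_2(\Z)\ltimes\Z^2)$, let
\[
\bu'=\left(\begin{pmatrix}0&1\\0&0\end{pmatrix},\begin{pmatrix}0\\1\end{pmatrix}\right),\qquad
\bu''=\left(\begin{pmatrix}0&1\\0&0\end{pmatrix},\begin{pmatrix}0\\0\end{pmatrix}\right).
\]
The flow of $\bu'$ is not loosely Kronecker, and it is not Kakutani equivalent to the flow of $\bu''$.
\end{Corollary}

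When the source does carry an action of $\fsl$, it need not be homogeneous, and no spectral gap is required.

\begin{Theorem}\label{thm:sl2}
Let the universal cover of $\SL_2(\R)$ act on a standard probability space, preserving the measure, with ergodic horocycle flow. Then {\rm (A2)} holds with this horocycle flow in place of $u^{(1)}_t$.
\end{Theorem}

Our Main Lemma (\S\ref{sec:main}) is a version of the matching lemmas of \cite{R79,KVW,LW2} that allows the two orbits to drift apart in the centralizer. The use of normalizing elements comes from \cite{LW2}, and the renormalized maps of \S\ref{sec:diag} come from \cite{R86,LW2}. Two arguments are new. In \S\ref{sec:radical} the drift serves as a clock: either it vanishes in the target and $\psi$ is equivariant in one more direction, or it measures time so accurately that $\tau(x,t)-vt$ is a coboundary. This replaces renormalization along the radical. In \S\ref{sec:diag}, a gap argument along the opposite horocycle flow replaces the ergodic theorem of \cite{LW2}. The proofs do not use the results of \cite{LW2,NW}. We do not treat homogeneous flows that are not unipotent.

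\section{Some preliminaries}

\subsection{Conventions}
A statement holds \textbf{on large sets} if, for each $\epsilon>0$, it holds on a compact set $\cK$ of measure greater than $1-\epsilon$. Constants in $\lesssim$ may depend on $\cK$, on the flows and on fixed exponents, but not on points or scales. We replace $\cK$ by smaller large sets finitely many times.

We use two standard tools. The first is the $L^2$ \emph{maximal inequality} for flows, iterated. Given finitely many flows and a set of measure close to one, there is a set of $x$, also of measure close to one, such that $g^{1}_{t_1}\cdots g^{n}_{t_n}x$ lies in the given set for all but a small proportion of the parameters in \emph{every} rectangle containing the origin.

The second is the \emph{Remez inequality} \cite{BG}. A vector valued polynomial of bounded degree that is at most $A$ on a proportion $f$ of an interval or rectangle is $\lesssim f^{-C}A$ on all of it. The corresponding bounds follow for its derivatives, and on dilated rectangles.

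\subsection{Two model flows}
In this subsection we pass to the universal cover of $G$. Write $U=\{u_t\}$, and let $G=S\ltimes\cR$ be a Levi decomposition. By ergodicity,
\begin{equation}\label{eq:erg}
\text{a homomorphism of $G$ that kills $U$ and has discrete image on $\Gamma$ is trivial.}
\end{equation}
The following structure is well known; cf.\ \cite{W}.

\begin{Lemma}\label{lem:structure}
The group $\Ad\Gamma$ is Zariski dense in $\Ad G$. There is a series $1=N_0<\dots<N_J=\cR$ of closed connected normal subgroups of $G$, each meeting $\Gamma$ cocompactly, whose successive quotients are vector groups on which $\cR$ acts trivially. In particular $\cR$ is nilpotent.
\end{Lemma}

\begin{proof}
By Chevalley's theorem, the Zariski closure of $\Ad\Gamma$ is the stabilizer of a point in a projective space. Push $m$ to that space. An ergodic probability measure for a unipotent flow on projective space is a point mass, so $G$ fixes the point.

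By Auslander's theorem \cite[8.24]{Rag}, the identity component of $\overline{\Gamma\cR}$ is solvable. It is normalized by $\Gamma$, hence by $G$, so it equals $\cR$. Thus $\Gamma\cap\cR$ is a lattice in $\cR$, and by Mostow's theorem $\Gamma$ meets the nilradical in a lattice \cite[Ch.~III]{Rag}. This gives a series with abelian quotients. Refine it until $\Gamma$ acts irreducibly over $\Q$ on each quotient. The Zariski closure of such an action is a reductive $\Q$-group, and the image of $\Gamma$ in its abelianization is discrete. By \eqref{eq:erg} this group is semisimple, so $\cR$ acts trivially.
\end{proof}

A \textbf{model flow} is a unipotent flow on a group $G$ with trivial center, of one of two types.
\begin{enumerate}
\item[(I)] $G$ is semisimple without compact factors, $\Gamma$ is a product of irreducible lattices, and $\bu$ lies in no ideal isomorphic to $\fsl(\R)$.
\item[(II)] $G=S\ltimes V$, with $S$ semisimple and $V$ a vector group. The group $\Lambda=\Gamma\cap V$ is a lattice in $V$, on which $\Gamma$ acts irreducibly over $\Q$. The component $\bu_S$ of $\bu$ lies in an ideal $\fh\cong\fsl(\R)$ of $\fs$ that acts nontrivially on $V$.
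\end{enumerate}

\begin{Lemma}\label{lem:model}
If $\bu$ is split, the flow is loosely Kronecker. Otherwise it has a model flow as an algebraic factor.
\end{Lemma}

\begin{proof}
If $\fg$ has trivial center, then $\Gamma Z(G)$ is discrete. Indeed, the identity component of its closure centralizes $\Gamma$, hence $G$. So we may divide by the center in the constructions below.

If $\bu_S\neq0$ lies in no ideal $\fsl(\R)$ of $\fs$, divide by $\cR$, the compact factors and the center. Then enlarge $\Gamma$ by finite index to a product. This gives type (I).

Suppose that $0\ne\bu_S$ lies in such an ideal $\fh$, and that $[\fh,\fr]\ne0$. Then $\fh$ acts nontrivially on $\fr/[\fr,\fr]$, hence on one of its $\Q$-irreducible quotients $V$. This gives type (II).

In the remaining cases $\bu$ is split. If $\bu_S=0$, then $S$ is trivial by \eqref{eq:erg}, and nilflows are loosely Kronecker \cite{K,ORW}. Otherwise $[\fh,\fr]=0$, so $U$ acts trivially on each $N_i/N_{i-1}$. By \eqref{eq:erg}, so does $G$. The flow is then a finite tower of compact group extensions of the flow on the adjoint noncompact semisimple quotient. That flow is loosely Kronecker \cite[Theorem 1.1]{KVW}, and ergodic compact group extensions preserve this property \cite[Theorem 7.3]{ORW}.
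\end{proof}

\subsection{Bowen norms}
Until \S\ref{sec:end}, $(Y=G/\Gamma,u_t)$ is a model flow. Let $N(U)$ and $C(U)$ be the normalizer and centralizer of $U$. Fix a faithful self-dual algebraic representation of $G$ on a Euclidean space $\cV$, containing a vector $\xi$ whose stabilizer is exactly $U$. We require $\cV$ to contain $\bigwedge^3\fg$ in type (I), and $\fs$ in type (II).

For $T\geq1$ put
\[
\|\eta\|_T=\max_{|t|\le T}\|u_t\eta\|,
\]
and let $|g|_T$ be the larger of the operator norms of $g$ and $g^{-1}$ for $\|\cdot\|_T$. Since $\det g=1$, either operator norm is bounded by a fixed power of the other. For a constant $d$, and for $T'\ge T$,
\begin{equation}\label{eq:norms}
(T/T')^{d}\lesssim \frac{|g|_{T'}}{|g|_T}\lesssim (T'/T)^d,\qquad |t|/T\lesssim|u_t|_T\lesssim(1+|t|/T)^d .
\end{equation}
On compact subsets of $N(U)$, the norms $|\cdot|_T$ are bounded uniformly in $T$. For $g\in C(U)$ we have $|g|_T\le\max\|g^{\pm1}\|$.

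Suppose that $\bu$ belongs to an $\fsl$-triple with semisimple element $\bh$, and put $a_T=\exp(\frac12\log T\,\bh)$. If $\eta$ lies in the isotypic component of highest weight $i$, then
\begin{equation}\label{eq:weight}
\|a_T\eta\|_T=\max_{|t|\le1}\|a_Tu_t\eta\|\asymp T^{i/2}\|\eta\|.
\end{equation}
Write matrices in blocks according to the isotypic components. By self-duality, the $(i,j)$ block of $g^{-1}$ is the adjoint of the $(j,i)$ block of $g$. Hence
\begin{equation}\label{eq:blocks}
|g|_T\asymp\max_{i,j}\,T^{|i-j|/2}\,\|(a_T^{-1}ga_T)_{ij}\|.
\end{equation}

\subsection{Absence of short returns}
The next proposition is the form in which we use the assumption that $\bu_2$ is not split. In type (I), the method of proof is that of \cite{KVW,LW2}.

\begin{Proposition}\label{prop:return}
There is $\theta>0$ such that almost every $y\in Y$ has the following property. For each $C$ and all sufficiently large $T$,
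\[
g\in\Stab(y),\quad |g|_T\le CT^\theta\quad\Longrightarrow\quad g=e .
\]
\end{Proposition}

The set $Y_0$ of such $y$ is $N(U)$-invariant, and $N(U)$ acts freely on it.

\begin{proof}
We start with an arithmetic remark. Suppose that a group acts on $\Z^n$, irreducibly over $\Q$, and preserves a subspace $V_0\subsetneq\R^n$. Then
\begin{equation}\label{eq:liouville}
\dist(\lambda,V_0)\gtrsim\|\lambda\|^{1-n}\qquad(0\ne\lambda\in\Z^n).
\end{equation}
Indeed, among the images of $\lambda$ under a fixed finite set spanning the group algebra, some $n$ have a nonzero integer determinant. Applying \eqref{eq:liouville} to the columns of $\gamma-1$, we see that if $\gamma$ acts nontrivially on $\Z^n$, then $\gamma-1$ has norm $\gtrsim\|\gamma\|^{1-n}$ on $\R^n/V_0$.

Let $H$ and $a_T$ come from a triple containing $\bu$ in type (I), or $\bu_S$ in type (II). Write $A\prec B$ for $A\lesssim T^{C\theta}B$, with $C$ independent of $\theta$. It suffices to treat $T=2^n$. For a.e.\ $y$, the returns of $a_2^{-n}y$ to some compact set have gaps $o(n)$. So $a_T^{-1}y=g_1\Gamma$ with $\|g_1\|\le T^\theta$ for large $n$. Put
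\[
E=\{a_T^{-1}ga_T:|g|_T\le T^{2\theta}\}.
\]
By Borel--Cantelli, it is enough to show that these points $g_1\Gamma$ have a nontrivial stabilizer element in $E$ only on a set of measure $\prec T^{-c}$, with $c>0$ independent of $\theta$. Note that a ball $\{\|g\|\prec1\}$ is covered by $\prec1$ translates of a unit ball, and contains $\prec1$ lattice points.

\emph{Type (I).} Let $f_\gamma(g)$ be the block of $g\gamma g^{-1}$ from $\cV^H$ to the other isotypic components. The $f_\gamma$ lie in a finite dimensional, translation invariant space of polynomial functions on $G$. The $\gamma\in G$ with $f_\gamma=0$ form the largest normal subgroup preserving $\cV^H$. This subgroup is a product of simple factors.

Let $S_0$ be the product of the simple factors to which $\bu$ projects nontrivially. No factor $S'$ of $S_0$ preserves $\cV^H$. If one did, all $S'$-conjugates of $H$ would fix $\bigwedge^3\fh$, so $[\fs',\fh]$ would normalize $\fh$. As $[\fs',\fh]$ is a nonzero sum of nontrivial $H$-modules, it would equal $\fh$. Then $\fh=\fs'$, which is excluded. The \L ojasiewicz inequality \cite[\S2.6]{BCR} now gives
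\[
\|f_\gamma\|\gtrsim\|\gamma\|^{-C}\|\mathrm{pr}_{S_0}\gamma-1\|^C .
\]
For $\gamma\in\Gamma\smallsetminus\{e\}$ we have $\|\mathrm{pr}_{S_0}\gamma-1\|\gtrsim\|\gamma\|^{-C}$. To see this, consider an irreducible factor in which $\gamma$ is nontrivial. By ergodicity it has a simple factor in $S_0$. If it is simple, use discreteness. If not, by Margulis arithmeticity \cite[Ch.~IX]{M} its lattice preserves a $\Z$-structure on a $\Q$-simple Lie algebra, and \eqref{eq:liouville} applies.

If $g_1\gamma g_1^{-1}\in E$, then \eqref{eq:blocks} gives $\|\gamma\|\prec1$ and $\|f_\gamma(g_1)\|\prec T^{-1/2}$. On the other hand, $1\prec\sup\|f_\gamma\|$ on each unit ball in our range. In a finite dimensional space of analytic functions, the set where a function is below $\epsilon$ times its supremum on a ball has measure $\lesssim\epsilon^c$ \cite[\S3]{KM}. Summing over the balls and over $\gamma$ finishes this case.

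\emph{Type (II).} The projection $\Gamma_S$ of $\Gamma$ to $S$ acts faithfully on $V$. Indeed, the kernel is discrete and is normalized by $H\Gamma_S$, which is dense in $S$ by ergodicity. So it is central in $S$, hence in $G$.

By \eqref{eq:weight}, applied to $\fs$, the $S$-components of elements of $E$ have norm $\prec1$. Two elements of $E$ with the same $S$-component differ by some $w\in V$ for which $w'=a_Twa_T^{-1}$ has $|w'|_T\prec1$. Thus $\|u_tw'u_{-t}\xi\|\prec1$ for $|t|\le T$. The orbit map $V\to V\xi$ is a proper polynomial map, since it is injective and unipotent orbits are closed. Hence the vectors $u_tw'u_{-t}\in V$ have norm $\prec1$. By \eqref{eq:weight},
\begin{equation}\label{eq:thin}
\|w\|\prec1,\qquad\dist(w,V^H)\prec T^{-1/2}.
\end{equation}
Here $V^H$ is a proper $S$-invariant subspace.

Write $g_1\Gamma=g_2\vartheta\Gamma$, with $g_2\in S$ and $\vartheta$ in a fundamental domain for $\Lambda$. Fix $g_2$. For $\gamma=(w_\gamma,\gamma_S)$, the corresponding stabilizer element has $V$-component $g_2(w_\gamma+(1-\gamma_S)\vartheta)$. If this element is in $E$ and $\gamma_S=e$, then \eqref{eq:liouville} and \eqref{eq:thin} force $w_\gamma=0$.

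There are $\prec1$ other possibilities for $\gamma_S$. For each of them, $(1-\gamma_S)\vartheta$ must lie, modulo $\Lambda$, in a fixed translate of a set of the form \eqref{eq:thin}. Only $\prec1$ translates by $\Lambda$ are relevant. By \eqref{eq:liouville}, the norm of $1-\gamma_S$ on $V/V^H$ is at least a constant times $T^{-C\theta}$. So these $\vartheta$ have measure $\prec T^{-1/2}$.
\end{proof}

\section{Reduction to a controlled map}

Let $(X,\mu)$ be the source in Theorem~\ref{thm:main} or~\ref{thm:sl2}. In the second case we take a compact model with a continuous action. Elements of the source group are printed in sans serif, so its flow is $\SU=\{\Su_t\}$. Let $\psi:X\to Y$ be a Kakutani factor map. Rescale $\bu$ so that $\int\alpha\,d\mu=1$, and put
\[
\sigma(x,t)=\tau(x,t)-t .
\]
Our goal is to show that $\sigma$ is a coboundary. Replacing $\psi$ by $u_{w}\psi$ adds $w(\Su_tx)-w(x)$ to $\sigma$, and preserves the property that $\psi(x)\in Y_0$ a.e.

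Call $\psi$ \textbf{controlled} if $|\sigma(x,t)|\le|t|/2$. We may assume this. Indeed, $w(x)=\sup_t(\sigma(x,t)-|t|/2)$ is finite by the ergodic theorem, and
\[
\sigma(x,t)+w(\Su_tx)=\sup_{t'}\big(\sigma(x,t')-|t'-t|/2\big)
\]
is $\frac12$-Lipschitz in $t$. For any controlled map cohomologous to $\psi$, the ratio $\sigma(x,t)/t$ converges a.e.\ and tends to zero in measure. So $\sigma(x,t)=o(t)$ a.e.

By Lusin's theorem, we take our large sets $\cK$ so that $\psi|_{\cK}$ is continuous and Proposition~\ref{prop:return} holds uniformly on $\psi(\cK)$. If $x,x'\in\cK$ are close, then $\psi(x')=k\psi(x)$ for a unique $k$ near $e$. We call $k$ their \textbf{displacement}.

Let $\cG$ be the group of source elements $g$ for which there is a coset $\rho(g)\in N(U)/U$ with
\[
\psi(gx)=\Theta(x,g)\psi(x),\qquad\Theta(x,g)\in\rho(g),\qquad\text{for a.e. }x.
\]
Then $\rho$ is a homomorphism that kills $\SU$, and $\Theta$ is a cocycle. Neither $\cG$ nor $\rho$ changes when $\psi$ is replaced by a cohomologous map. On a connected Lie subgroup of $\cG$, the homomorphism $\rho$ is measurable, hence continuous. By comparing $x$ and $gx$ with a generic third point of their orbit, we obtain two further facts on such a subgroup. The identity above holds whenever $x$ and $gx$ lie in a fixed conull set. Also, $\Theta(x,g)$ is bounded when $g$ is bounded and $x,gx$ lie in a large set.

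\begin{Lemma}\label{lem:constant}
Let $g_s$ be a one-parameter subgroup with $g_s\SU g_{-s}\subset\cG$. Suppose that for each small $s$ we have $\psi(g_sx)\in N(U)\psi(x)$ on a set of positive measure. Then $g_s\in\cG$.
\end{Lemma}

\begin{proof}
The set in question is $\SU$-invariant, hence conull. We obtain a measurable cocycle $n_s(x)\in N(U)/U$ over $g_s$, with $n_s(\Su_tx)=\rho(g_s\Su_tg_{-s})n_s(x)$. So the law of $n_s$ is invariant under the group $\rho(g_s\SU g_{-s})$. Measurable cocycles are continuous in measure, so this law concentrates at $e$ as $s\to0$. Since Lie groups have no small subgroups, $\rho(g_s\SU g_{-s})$ is trivial for small $s$. By ergodicity, $n_s$ is constant.
\end{proof}

Next we remove the translations along compact orbits; compare \cite{NW}.

\begin{Lemma}\label{lem:compact}
Let $N\subset\cG$ be a closed connected solvable normal subgroup of the source group with compact orbits. There are a compact torus $K\subset C(U)$ and a homomorphism $\tilde\rho:N\to K$ such that $\psi$ is cohomologous to a controlled map with $\psi(nx)=\tilde\rho(n)\psi(x)$.
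\end{Lemma}

\begin{proof}
Since $N(U)$ acts freely on $Y_0$, the homomorphism $\rho$ kills the cocompact stabilizer in $N$ of a generic point. So $\rho(N)$ is a compact torus, and it lifts to a torus $K\subset C(U)$.

For $x'=nx$, write $\psi(x')=\tilde\rho(n)u_{\beta(x,x')}\psi(x)$. Let $w(x)$ be the smallest median of $\beta(x,\cdot)$ for the invariant probability measure on $Nx$. Then $w(x)=\beta(x,x')+w(x')$, so $u_w\psi$ is $\tilde\rho$-equivariant. Taking medians over $x'$ in
\[
\beta(\Su_tx,\Su_tx')+\sigma(x,t)=\beta(x,x')+\sigma(x',t)
\]
gives $|w(\Su_tx)+\sigma(x,t)-w(x)|\le|t|/2$.
\end{proof}

In this situation $\tau$ is $N$-invariant. We can then \textbf{pass to the quotient} $N\backslash X$, composing $\psi$ with a Borel section. The only effect is that $\Theta$ acquires a factor in $K$.

\section{Main lemma}\label{sec:main}

For $j\ge0$, let $F_j$ be the simply connected group whose Lie algebra has basis $\Su,e_0,\dots,e_j$, with nonzero brackets $[e_i,\Su]=e_{i+1}$ for $i<j$. It is generated by $\Su_t$ and $\Sbb_s=\exp(se_0)$. Let $\Bx(T,R)$ be the set of endpoints of time one paths from $e$ with right invariant velocity $f_1T\Su+f_2Re_0$, where $|f_i|\le1$. The automorphism given by $\Su\mapsto T\Su$, $e_0\mapsto Re_0$ carries $\Bx(1,1)$ onto $\Bx(T,R)$. Each box is comparable to a rectangle in coordinates of the second kind, so the maximal inequality applies to all boxes at once. For $0<s\le1$, the sets $B(p,\ell)=\Bx(\ell,s\ell)p$ are the balls of a right invariant metric, with a doubling constant independent of $s$.

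Let $L$ be $\R$, or some $F_j$ with this metric. Let $\bz\in\fg$ be nilpotent and commute with $\bu$, with $\bz=0$ or $\bz\notin\R\bu$. Put $W(t,r)=\exp(t\bu+r\bz)$. Let $E\subset L$ be measurable and $2\le T\le\infty$. Suppose that for $p,q\in E$ we are given, measurably, points $y_p,y'_p\in Y_0$ and elements $k_p\in G$ and $\Theta_{qp},\Theta'_{qp}\in N(U)$ with
\[
y'_p=k_py_p,\qquad y_q=\Theta_{qp}y_p,\qquad y'_q=\Theta'_{qp}y'_p .
\]
We make three assumptions.
\begin{enumerate}
\item[(M1)] Proposition~\ref{prop:return} holds uniformly for the $y_p$, and $\|k_p-1\|\le\delta$.
\item[(M2)] If $\dist(p,q)\le T$ and $\ell=1+\dist(p,q)$, then
\[
\Theta_{qp}=nW(t,r),\qquad\Theta'_{qp}=n'W(t',r'),\qquad |t|,|t'|\lesssim\ell^{1+\kappa},
\]
with $n,n'$ in a fixed compact subset of $N(U)$. If $\bz\ne0$, then also $|r|,|r'|\lesssim s\ell$ and $|r'+st'-r|\lesssim\ell^\kappa$. If $\bz=0$, we set $r=r'=s=0$ in these formulas.
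\item[(M3)] As $q$ ranges over a subset of $E$ that fills a proportion $f$ of $B(p,\ell)$, where $1\le\ell\le T$, the pairs $(t,r)$ cover an area $\gtrsim f^2s\ell^2$. So do the pairs $(t',r')$. If $\bz=0$, we ask instead that $t$ and $t'$ each cover a length $\gtrsim f\ell$.
\end{enumerate}
In our applications, $y_p$ and $y'_p$ are values of $\psi$ along two $L$-orbits, up to a bi-Lipschitz reparametrization. Along each $\SU$-line in such an orbit, $r$ is constant and $t$ is a bi-Lipschitz function of time. So (M3) always follows from Fubini's theorem.

Define
\[
\gamma_{qp}=k_q^{-1}\Theta'_{qp}k_p\Theta_{qp}^{-1}\in\Stab(y_q),
\]
and write $p\sim q$ if $\gamma_{qp}=e$. This is an equivalence relation. Fix $\epsilon_0>0$, small in terms of the doubling constant of $L$. Call $p\in E$ \textbf{regular} if $E$ fills a proportion at least $1-\epsilon_0$ of $B(p,\ell)$ for all $1\le\ell\le T$.

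\begin{Lemma}[Main Lemma]\label{lem:main}
There is $\kappa\in(0,\frac12)$, depending only on $Y$, with the following property. Suppose that $\delta$ is small in terms of the constants in {\rm(M1)--(M3)}, independently of $s$ and $T$. Then the class of a regular point $p$ fills a proportion at least $1-2\epsilon_0$ of $B(p,\ell)$ for $1\le\ell\le T/2$. Regular points at distance at most $T/4$ are equivalent.
\end{Lemma}

\begin{proof}
Fix a ball $B$ of radius $\ell_*\le T/2$. We first show that one class contains all of $E\cap B$, apart from a set of measure $\epsilon_0|B|$. Take $\ell_0$ large, and put $\ell_{i+1}=\ell_i^{1+\kappa}$. Let $E_0=E\cap B$. As long as $\ell_i<2\ell_*$, put
\[
E_{i+1}=\{p\in E_i:|E_i\cap B(p,\ell_i)|\ge\ell_i^{-\kappa}|B(p,\ell_i)|\}.
\]
Covering $B$ by balls of radius $\ell_i/2$ shows that $|E_i\smallsetminus E_{i+1}|\lesssim\ell_i^{-\kappa}|B|$. The total loss is at most $\epsilon_0|B|$ if $\ell_0$ is large. So it suffices to prove that \emph{points of $E_i$ at distance at most $\ell_i$ are equivalent}.

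For $i=0$, the element $\gamma_{qp}$ is within $O_{\ell_0}(\delta)$ of a compact subset of $N(U)$. Choose $T_1$ so large that Proposition~\ref{prop:return} applies at $T_1$ and $|\cdot|_{T_1}<T_1^\theta/2$ on this compact set. For small $\delta$ we get $|\gamma_{qp}|_{T_1}\le T_1^\theta$, so $\gamma_{qp}=e$.

For the induction step, put $\ell=\ell_i$, and take $p,q\in E_{i+1}$ at distance at most $\ell^{1+\kappa}$. Write $A\prec A'$ for $A\lesssim\ell^{C\kappa}A'$, where $C$ depends only on $\cV$. Let $\mix{g}$ be the norm of $g$ as an operator from $\|\cdot\|_\ell$ to $\|\cdot\|$. Then $\mix{g_1gg_2}\le\|g_1\|\mix{g}|g_2|_\ell$.

Consider the operator valued polynomial
\[
Q(t',r')=W(t',r')\,k_p\,W(0,-r'-st').
\]
If $p_1\in E_i\cap B(p,\ell)$, then $p_1\sim p$. So, with the parameters of the pair $(p_1,p)$,
\[
Q(t',r')=n'^{-1}k_{p_1}n\,W(t,r-r'-st'),
\]
and $\mix{Q(t',r')}\prec1$ by (M2) and \eqref{eq:norms}. By (M3) and Remez, $\mix{Q}\prec1$ throughout the range $|t'|\prec\ell$, $|r'|\prec s\ell$.

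Now let $q_1\in E_i\cap B(q,\ell)$. With the parameters of the pair $(q_1,p)$,
\[
\gamma_{q_1p}=k_{q_1}^{-1}n'\,Q(t',r')\,W(-t,r'+st'-r)\,n^{-1},
\]
so $\mix{\gamma_{q_1p}}\prec1$. Since $q_1\sim q$, we also have $\gamma_{q_1p}=\Theta_{q_1q}\gamma_{qp}\Theta_{q_1q}^{-1}$. Hence
\[
\mix{W(t,r)\gamma_{qp}W(t,r)^{-1}}\prec1
\]
for the parameters $(t,r)$ of all the pairs $(q_1,q)$. By (M3) and Remez, this bound holds for $r=0$ and all $|t|\le\ell$. Therefore $\|u_t\gamma_{qp}\eta\|\prec\|u_t\eta\|_\ell\lesssim\|\eta\|_\ell$ for these $t$, and so $|\gamma_{qp}|_\ell\prec1$. Choose $\kappa$ with $C\kappa<\theta$ for the resulting $C$. If $\ell_0$ is large, Proposition~\ref{prop:return} gives $\gamma_{qp}=e$.

Finally, let $p$ be regular. The dominant class in $B(p,1)$ contains $p$. The dominant classes in concentric balls whose radii differ by a factor at most $2$ overlap, so they coincide. The same overlap argument applies to $B(p,\ell)\subset B(q,2\ell)$ when $p$ and $q$ are both regular.
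\end{proof}

Constant factors in $T$ will not matter, and we ignore them when applying the lemma. We need two supplements.

\begin{Lemma}\label{lem:bowen}
Let $K\subset C(U)$ be a compact torus. There is a neighbourhood $\Omega$ of $e$ such that, if $k\in\Omega$ and $u_tk\in\Omega KU$ for a tenth of the $t\in[0,T]$, then $|k|_T\lesssim1$.
\end{Lemma}

\begin{proof}
By Chevalley's theorem, some vector $\xi_K$ in an algebraic representation has stabilizer $KU$. By Remez, $u_tk\xi_K$ is close to $\xi_K$ for all $t\in[0,T]$. Orbits are locally closed, so $u_tkU$ stays in a fixed compact subset of $G/U$.

Choose a smooth function $h:G\to\R$ with $h(gu_t)=h(g)+t$. The derivative of $h(u_tk)$ is a continuous function of $u_tkU$, so it is bounded. Thus $u_tk=g_tu_{h_t}$ with $g_t$ bounded and $|h_t|\lesssim T$. This gives $\|k\eta\|_T\lesssim\|\eta\|_T$.
\end{proof}

Let $F_j$ act on $X$. Call a pair $x,\Sbb_sx\in\cK$ \textbf{$T$-good} if $\Su_tx$ and $\Sbb_s\Su_tx$ lie in $\cK$ for $99\%$ of the $t\in[0,T]$.

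\begin{Lemma}\label{lem:connect}
If $\mu(\cK)$ is close to one, there is a set $\cK'$, of measure close to one, with the following property for all $T,R,T_1>0$. If $g\in\Bx(T,R)$ and $x,gx\in\cK'$, then one can go from $x$ to $gx$ in boundedly many steps $\Su_t$, $|t|\le T$, and $\Sbb_s$, $|s|\le R$, whose product is $g$. All vertices lie in $\cK$, and each $\Sbb$-step joins a pair that is $T_1$-good in one of its two orders.
\end{Lemma}

\begin{proof}
Take a random alternating product of $n$ such steps, with independent uniform parameters. A sufficiently long product map is a submersion somewhere, and the steps generate $F_j$. So for large $n$, the law of the product dominates a fixed multiple of normalized Haar measure on $\Bx(2T,2R)$. By dilation, $n$ and this multiple do not depend on $T$ or $R$.

The probability that the path from $x$ violates a requirement is bounded by a sum of iterated maximal functions of $1_{X\smallsetminus\cK}$ at $x$. For goodness, use Markov's inequality and one more average, over $t\in[0,T_1]$. Let $\cK'$ be the set where this sum is small. Then admissible paths from $x$ reach $px$ for two thirds of the $p\in\Bx(T,R)$, and so do admissible paths from $gx$. Concatenate two paths with the same $p$.
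\end{proof}

\section{Compatibility with the radical}\label{sec:radical}

\begin{Proposition}\label{prop:radical}
In the setting of Theorem~\ref{thm:main}, either $\sigma$ is a coboundary or the radical of $G_1$ is contained in $\cG$.
\end{Proposition}

\subsection{The inductive step}
Take $G_1$ simply connected, with the series of Lemma~\ref{lem:structure}, and suppose that $N_i\subset\cG$. Apply Lemma~\ref{lem:compact} and pass to the quotient by $N_i$. Let $Z_j$ be the kernel of $(\ad\Su)^j$ on $\Lie(N_{i+1}/N_i)$. Suppose that the preimage of $\exp Z_j$ lies in $\cG$, and take $e_0\in Z_{j+1}$. By induction on $j$ and $i$, it suffices to show that either a lift of $\Sbb_s=\exp(se_0)$ lies in $\cG$, or $\sigma$ is a coboundary.

The elements $\Su$ and $e_0$ define an action of $F=F_j$ on the quotient. Let $L$ be the subgroup generated by $\Su_t$ and $\Sc_r=\exp(re_1)$. It is $\R$ if $j=0$. Otherwise it is a copy of $F_{j-1}$, with $\Sc$ in the role of $\Sbb$. Let $t(p)$ and $r(p)$ be the homomorphisms $L\to\R$ given by the coefficients of $\Su$ and $e_1$.

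The lifts of $L$ form a connected subgroup of $\cG$. Its image under $\rho$ normalizes the torus $K$, and hence centralizes it. Since $\rho$ kills $\SU$, and hence its normal closure, we can write
\begin{equation}\label{eq:theta}
\Theta(x,p)=\omega\exp(r(p)\zeta)\,u_{\beta(x,p)},\qquad\omega\in K,
\end{equation}
where $\zeta\in\Lie N(U)$ commutes with $K$. For $j=0$ we take $\zeta=0$.

Conjugation $\varphi$ by $\Sbb_s$ sends $\Su$ to $\Su+se_1$ and fixes $e_1$. Thus
\[
t(\varphi p)=t(p),\qquad r(\varphi p)=r(p)+st(p),
\]
and $\varphi$ preserves volume and is $2$-bi-Lipschitz for the metric with parameter $s$. We apply the Main Lemma to
\[
y'_p=\psi(px),\qquad y_p=\psi(\Sbb_spx)=\psi(\varphi(p)\Sbb_sx).
\]
Here $E$ is the set of $p$ for which both arguments lie in a large set, and $k_p$ is their displacement. Write $k=k_e$. Negative $s$ are handled by changing the sign of $e_0$.

Call $(s,T)$ \textbf{admissible} if (M2) holds for these data. By the maximal inequality, there is then a large set $\cK$ such that, for small $s$,
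\begin{equation}\label{eq:lift}
\Theta(x,p)\,k=k_p\,\Theta(\Sbb_sx,\varphi p)
\end{equation}
whenever $p\in\Bx_L(T,sT)$ and $x,\Sbb_sx,px,\Sbb_spx\in\cK$. If only $x,\Sbb_sx\in\cK$ is known, then \eqref{eq:lift} holds for at least half of that box. For $p=\Su_t$ it reads
\begin{equation}\label{eq:line}
\omega'u_{\tau(x,t)}k=k_p\,\omega\exp(st\zeta)\,u_\beta,\qquad \omega,\omega'\in K .
\end{equation}

\subsection{Polynomial bounds}
Lemma~\ref{lem:connect}, applied to $L$, gives $|\beta|\lesssim T$ on $\Bx_L(T,O(1))$, on large sets. So $(s,T)$ is admissible, with $\bz=0$, whenever $sT\lesssim1$. By \eqref{eq:line} and Lemma~\ref{lem:bowen}, there is $\delta_1>0$ such that
\begin{equation}\label{eq:initial}
|k|_T\lesssim1\quad\text{for $T$-good pairs with $s$ small and $sT\le\delta_1$.}
\end{equation}

We claim that $\zeta$ has no hyperbolic Jordan component. Fix $\eta\in\cV^U$, use a $K$-invariant norm, and fix a generic $x$. Let $s\to0$ along values for which the pair is $(1/s)$-good. By \eqref{eq:line} and $\sigma=o(t)$, the polynomials $r\mapsto\|u_{r/s}k\eta\|^2$ are within $o(1)$ of $\|\exp(r\zeta)\eta\|^2$ on a fixed proportion of $[0,1]$. By Remez, a subsequence of them converges. So this analytic function agrees with a polynomial on a set of positive measure, and hence everywhere. Since $N(U)/U$ acts faithfully on $\cV^U$, the claim follows.

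Enlarge $K$ to a torus containing the elliptic part of $\exp(r\zeta)$. Then \eqref{eq:theta} becomes
\[
\Theta(x,p)=\omega\,W(\beta(x,p),r(p)),
\]
where $\bz$ is nilpotent and commutes with $\bu$ and $K$. If $\bz\in\R\bu$, we absorb it into $\beta$ and take $\bz=0$. In either case $\beta$ is now an additive cocycle.

\begin{Lemma}\label{lem:poly}
There is $\nu$ such that $|\beta(x,\Sc_r)|\lesssim(1+|r|)^\nu$ for $x,\Sc_rx$ in large sets. If $\bz=0$, one may take $\nu=1+\kappa$.
\end{Lemma}

\begin{proof}
We may assume $r\ge2$. Fix $0<\epsilon\le\kappa/3$ with $d\epsilon<\theta/2$, and define $T$ by
\[
T^{1+\epsilon}=|\beta(x,\Sc_r)|.
\]
We may assume that $T/r$ is larger than any fixed constant. By dilation, $\Sc_r\in\Bx_F(CT,Cr/T)$. Join $x$ to $\Sc_rx$ by Lemma~\ref{lem:connect}. Multiply the values of $\Theta$ along the $\Su$-steps and the displacements along the $\Sbb$-steps. This gives $\Pi\in G$ with $\psi(\Sc_rx)=\Pi\psi(x)$.

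Suppose that $|\Pi|_T$ and $|W(0,r)|_T$ are at most $A$, where $A\le T^{\theta/10}$. Then $\Theta(x,\Sc_r)^{-1}\Pi$ stabilizes $\psi(x)$, and its norm $|\cdot|_T$ is $\lesssim A^2T^{d\epsilon}$. By Proposition~\ref{prop:return} it is trivial. Hence, by \eqref{eq:norms},
\begin{equation}\label{eq:AT}
T^\epsilon\lesssim|u_{\beta(x,\Sc_r)}|_T\lesssim A^2 .
\end{equation}

Choose $T_1$ to be a small multiple of $T/r$. By \eqref{eq:initial} and \eqref{eq:norms}, each displacement has $|k|_T\lesssim r^d$. So we may take $A\lesssim r^C$. Either $A>T^{\theta/10}$ or \eqref{eq:AT} holds, and in both cases $T\lesssim r^{C'}$. This proves the first assertion.

Now let $\bz=0$, and suppose that the bound holds with some $\nu>1+\kappa$. By Lemma~\ref{lem:connect}, $|\beta|\lesssim\ell+(s\ell)^\nu$ on $\Bx_L(\ell,s\ell)$. So $(s,T)$ is admissible whenever $(sT)^\nu\lesssim T^{1+\kappa}$. If $T\ge r^{\nu/(1+\kappa)}$, this covers all the $\Sbb$-steps. Take $T_1=T$. Then \eqref{eq:line} and Lemma~\ref{lem:bowen} give $A\lesssim1$, and \eqref{eq:AT} bounds $T$. Thus $\nu$ may be replaced by $\max\{1+\kappa,(1+\epsilon)\nu/(1+\kappa)\}$. Finitely many repetitions reach $1+\kappa$.
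\end{proof}

\emph{Suppose that $\bz=0$.} Then $|\beta|\lesssim\ell^{1+\kappa}$ on $\Bx_L(\ell,\ell)$, so $(s,\infty)$ is admissible. Fix a small $s$ and a generic $x\in\cK\cap\Sbb_{-s}\cK$. By \eqref{eq:line}, the polynomial $u_tk\xi$ is bounded along an unbounded set of times. So it is constant, which means that $k\in N(U)$. Lemma~\ref{lem:constant}, applied before passing to the quotient, shows that the lift of $\Sbb_s$ lies in $\cG$.

\subsection{Reading time from the drift}
It remains to show that $\sigma$ is a coboundary when $\bz\ne0$. Extend $\sigma$ to a cocycle on $L$ by
\[
\sigma(x,p)=\beta(x,p)-t(p).
\]
Replacing $\bz$ by $\bz+\lambda\bu$ subtracts $\lambda r(p)$ from $\sigma$. In the notation of (M2) we have $r'+st'-r=s\sigma$. So $(s,T)$ is admissible provided that, on large sets,
\begin{equation}\label{eq:adm}
|\sigma|\lesssim\min(\ell^{1+\kappa},\ell^\kappa/s)\quad\text{on }\Bx_L(\ell,s\ell),\qquad1\le\ell\lesssim T .
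\end{equation}

Since $\bz\xi\ne0$, there are $\eta_1,\eta_2\in\cV^U$ with $\bz\eta_1=\eta_2\ne0$ and $\bz\eta_2=0$. For $x,\Sbb_sx\in\cK$, define polynomials in $(t',r')$ by
\[
P_i=W(t',r')k\eta_i,\qquad D=\|P_2\|^2,\qquad P=\langle(r'+st')P_2-P_1,\,P_2\rangle .
\]
Suppose that \eqref{eq:lift} holds at $p$, and put $(t',r')=(\beta(x,p),r(p))$. Then $W(t',r')k=gW(t,r)$, where $g$ is bounded and $r=r'+st(p)$. Therefore $P_2=g\eta_2$ and $P_1=g\eta_1+rP_2$. It follows that
\begin{equation}\label{eq:clock}
D(t',r')\asymp1,\qquad P(t',r')=s\,\sigma(x,p)\,D(t',r')+O(1).
\end{equation}

Assume \eqref{eq:adm}, and assume also that $|\sigma|\lesssim M$ on $\Bx_L(T,sT)$, where $1/s\le M\lesssim T$. Equation \eqref{eq:clock} holds on half of this box. By (M3) and Remez, $D\lesssim1$ and $|P|\lesssim sM$ on the rectangle $|t'|\le T$, $|r'|\le sT$. Since $D(0,0)\asymp1$, the function $f=P/(sD)$ is smooth on a fixed fraction of this rectangle around the origin. There it satisfies
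\begin{equation}\label{eq:tame}
|\partial_{t'}^a\partial_{r'}^bf|\lesssim_{a,b}\frac{M}{T^a(sT)^b},\qquad\sigma(x,p)=f(\beta(x,p),r(p))+O(1/s),
\end{equation}
the second relation holding when $p\in\Bx_L(T,sT)$ and $px,\Sbb_spx\in\cK$.

We use \eqref{eq:tame} for $p=\Su_t$ and for $p=\Sc_r$. For $x$ in a large set, the maximal inequality lets us choose $s$ in any given dyadic range so that $\Sbb_sx\in\cK$, and so that $px,\Sbb_spx\in\cK$ for $99\%$ of the $t$, and of the $r$, in given intervals starting at $0$. We combine this with a Campanato type lemma.

\begin{Lemma}\label{lem:camp}
Let $h(x,r)$ be a real cocycle over a probability preserving flow $\Sc_r$, and let $\gamma>0$ be a non-integer. Suppose that, for $x$ in large sets and all large $R$, the function $h(x,\cdot)$ is within $O(R^\gamma)$ of a polynomial of bounded degree on $99\%$ of $[0,R]$. Then there is a measurable $\lambda$, equal to zero if $\gamma>1$, such that
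\[
|h(x,r)-\lambda(x)r|\lesssim(1+|r|)^\gamma\qquad\text{for $x,\Sc_rx$ in large sets.}
\]
\end{Lemma}

\begin{proof}
By Remez, the coefficients of $r^i$ in the polynomials for $R$ and $2R$ differ by $O(R^{\gamma-i})$. Summing over dyadic $R$, we find a single polynomial $P_x(r)=\sum_{i>\gamma}\lambda_i(x)r^i$ that works for all large $R$. We may assume that the $\lambda_i$ are bounded on $\cK$.

Let $x$ and $x'=\Sc_{r_0}x$ lie in $\cK$, with $r_0\geq0$, and let $R$ be a large multiple of $1+r_0$. The cocycle identity gives
\[
P_x(r_0+r)=h(x,r_0)+P_{x'}(r)+O(R^\gamma)
\]
on half of $[0,R]$, hence on all of it. At $r=0$ we get $h(x,r_0)=P_x(r_0)+O(R^\gamma)$. If $P_x$ has degree $i\ge2$, the coefficient of $r^{i-1}$ gives $\lambda_i(x)r_0=O(1+r_0^{\gamma-i+1})$. This is impossible as $r_0\to\infty$ along returns to $\cK$. Finally, the coefficient of $r$ gives $\lambda_1(x)-\lambda_1(x')=O(R^{\gamma-1})$, which handles negative times.
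\end{proof}

\emph{A first power saving.} Take $\nu\ge1$ as in Lemma~\ref{lem:poly}. Put $\delta=\min(\kappa,1/\nu)$ and $s\asymp T^{\delta-1}$. By Lemma~\ref{lem:connect}, $|\sigma|\lesssim\ell$ on $\Bx_L(\ell,s\ell)$ for $1\le\ell\lesssim T$. So \eqref{eq:adm} holds, and we may take $M=T$.

Expand $f(\cdot,0)$ to first order. For $99\%$ of the $t\le T^{1-\delta/2}$ we get
\[
\tau(x,t)-t=c\,\tau(x,t)+O(T^{1-\delta}),
\]
with $c$ independent of $t$. As $\tau\asymp t$, we have $1-c\asymp1$. So $\sigma(x,\cdot)$ is linear up to $O(T^{1-\delta})$ at these times. Lemma~\ref{lem:camp} applies with $\gamma=(1-\delta)/(1-\delta/2)<1$, and $\lambda=0$ because $\sigma=o(t)$.

Together with Lemmas~\ref{lem:poly} and~\ref{lem:connect}, this proves the following statement for some $a\in(0,1)$:
\begin{equation}\tag{$S_a$}
|\sigma|\lesssim T^a+R^{\nu}\ \text{ on }\Bx_L(T,R)\text{ for }T,R\ge1,\text{ on large sets, where }\nu=\frac a{1-a}.
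\end{equation}

\emph{Improving the exponent.} Assume $(S_a)$, and put
\[
\delta=\tfrac12\kappa a(1-a)^2,\qquad s\asymp T^{\delta-a},\qquad M=T^{a+\nu\delta}.
\]
For $1\le\ell\lesssim T$ we have $s\lesssim\ell^{\delta-a}$. Therefore
\[
\ell^a+(s\ell)^\nu\lesssim\ell^{a+\nu\delta}\le\ell,\qquad s\big(\ell^a+(s\ell)^\nu\big)\lesssim\ell^{(1+\nu)\delta}\le\ell^\kappa .
\]
So \eqref{eq:adm} and \eqref{eq:tame} hold. In \eqref{eq:tame} we may replace $\beta(x,p)$ by $t(p)$, at a cost of $O(M^2/T)$. This cost is $O(T^{a-\delta})$, since $(2\nu+1)\delta\le1-a$.

Now expand $f$ at the origin to a high order depending only on $a$. We find that $\sigma(x,\Su_t)$ is within $O(T^{a-\delta})$ of a polynomial for $99\%$ of the $t\le T^{1-\delta/2}$. The same holds for $\sigma(x,\Sc_r)$, for $99\%$ of the $r\le T^{1-a+\delta/2}$. Put $a'=a-\delta/2$. Then
\[
\frac{a-\delta}{1-\delta/2}<a',\qquad\frac{a-\delta}{1-a+\delta/2}<\frac{a'}{1-a'} .
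\]
By Lemma~\ref{lem:camp}, $\sigma(x,\Su_t)$ grows with exponent at most $a'$, and $\sigma(x,\Sc_r)-\lambda(x)r$ grows with an exponent $\gamma\le a'/(1-a')$.

The function $\lambda$ is constant. Only the case $\gamma<1$ needs proof. Fix $t$, and write $\Sc_r\Su_t=p_r\Su_t\Sc_r$. Then $p_r\in\Bx_L(Cr,C)$ for large $r$. By $(S_a)$,
\[
\sigma(\Su_tx,\Sc_r)=\sigma(x,\Sc_r)+O(r^a)
\]
whenever the points involved lie in a large set. For $x$ in a set of measure close to one, this happens for arbitrarily large $r$. So $\lambda$ is $\SU$-invariant, hence constant.

Replace $\bz$ by $\bz+\lambda\bu$. Lemma~\ref{lem:connect} then gives $(S_{a'})$. Since $\delta$ is a positive continuous function of $a\in(0,1)$, finitely many steps give $(S_a)$ with $a\le\kappa/2$.

\emph{Conclusion.} Now $|\sigma|\lesssim\ell^\kappa$ on $\Bx_L(\ell,\ell)$, so $(s,\infty)$ is admissible for a fixed small $s$. By \eqref{eq:clock} and Remez, $D$ is bounded on $\R^2$ and $P$ grows sublinearly. Both polynomials are therefore constant.

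Put $\cK_s=\cK\cap\Sbb_{-s}\cK$. By \eqref{eq:clock}, $\sigma(x,t)$ is bounded when $x,\Su_tx\in\cK_s$. So
\[
w(x)=\sup\{\sigma(x,t):\Su_tx\in\cK_s\}
\]
is finite a.e., and $\sigma(x,t)=w(x)-w(\Su_tx)$. This proves Proposition~\ref{prop:radical}.\qed

\section{The diagonalizable group and renormalization}\label{sec:diag}

We now work either in the setting of Theorem~\ref{thm:sl2}, with $\cR$ trivial, or in that of Theorem~\ref{thm:main}, with the radical $\cR$ contained in $\cG$ and $\Su_S\ne0$. Complete $\Su_S$ to an $\fsl$-triple in the Levi subalgebra. Let $\Sa(\lambda)$ correspond to $\operatorname{diag}(\lambda,\lambda^{-1})$, and let $\Sv_s$ be the opposite horocycle flow. Apply Lemma~\ref{lem:compact} to $\cR$.

\subsection{Compatibility with the diagonalizable group}
On the quotient by $\cR$, the element $\Sa(\lambda)$ normalizes $\SU$. For $\lambda$ near $1$, apply the Main Lemma to $\psi(\Su_tx)$ and $\psi(\Sa(\lambda)\Su_tx)$, with $L=\R$, $\bz=0$ and $T=\infty$. As in \S\ref{sec:radical}, the displacement lies in $N(U)$ on a set of positive measure. By Lemma~\ref{lem:constant}, $\Sa(\lambda)\in\cG$.

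We now return to $X$ itself. The element $d\rho(\Su_S)$ lies in the Lie algebra of the torus $\rho(\cR)$, which is centralized by $\rho(\Sa(\lambda))$. But $\Ad(\Sa(\lambda))\Su_S=\lambda^2\Su_S$, so $d\rho(\Su_S)=0$. Write $\exp(t\Su_S)=n_t\Su_t$ with $n_t\in\cR$. Then $\tilde\rho(n_t)=e$, and so
\[
\psi(\exp(t\Su_S)x)=u_{\tau(x,t)}\psi(x).
\]
We may therefore replace $\Su$ by $\Su_S$ without changing $\tau$. The new flow need not be ergodic, but the rest of this section does not use ergodicity.

Lift $\rho(\Sa(\lambda))$ to $A(\lambda)=\exp(\log\lambda\cdot\bh)\in N(U)$, and write
\[
\psi_\lambda(x)=A(\lambda)^{-1}\psi(\Sa(\lambda)x)=u_{\alpha_\lambda(x)}\psi(x).
\]
Compare the two expressions for $\psi_\lambda(\Su_tx)$, divide by $t$, and let $t\to\infty$. This shows that $\Ad(A(\lambda))\bu=\lambda^2\bu$. The same comparison then gives
\begin{equation}\label{eq:renorm}
\lambda^{-2}\sigma(\Sa(\lambda)x,\lambda^2t)=\sigma(x,t)+\alpha_\lambda(\Su_tx)-\alpha_\lambda(x).
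\end{equation}

\subsection{The opposite horocycle flow}

\begin{Lemma}\label{lem:opposite}
The element $\bh$ is the semisimple element of an $\fsl$-triple containing $\bu$. On large sets, if $s>0$ is small and $\psi(\Sv_sx)=k\psi(x)$ is the displacement, then
\begin{enumerate}
\item[(B1)] $|k|_T\lesssim1$ for $1\le T\le1/s$;
\item[(B2)] $\|\Ad(u_tk)\bu\|\gtrsim(st)^2$ whenever $|st|$ is large.
\end{enumerate}
\end{Lemma}

\begin{proof}
With $\lambda=1+st$ we have
\[
\Su_t\Sv_s=\Sv_{s/\lambda}\,\Sa(\lambda)\,\Su_{t/\lambda}.
\]
Apply the Main Lemma to $y'_t=\psi(\Su_t\Sv_sx)$ and $y_t=\psi(\Su_{t/\lambda}x)$ for $|st|\lesssim\delta_1$, where $\delta_1$ is small. For $x,\Sv_sx$ in a large set and every $1\le T\le\delta_1/s$, we get
\[
u_{t'}k=k_tu_{\tau(x,t/\lambda)},\qquad t'=\tau(\Sv_sx,t),
\]
for $90\%$ of the $t\in[0,T]$. Lemma~\ref{lem:bowen} and \eqref{eq:norms} give (B1).

If $x'$ and $\Sa(\lambda)x'$ lie in a large set and $\lambda$ is near $1$, their displacement equals $\Theta(x',\Sa(\lambda))$. This follows as in the case $i=0$ of the Main Lemma. By uniform continuity, $k_t=(A(\lambda)+o(1))u_{O(1)}$ as $s\to0$. By Egorov's theorem we may assume that $\sigma=o(t)$ uniformly. So at the times above
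\begin{equation}\label{eq:shear}
u_{t'}k=(A(1+st)+o(1))\,u_{t''},\qquad t'=t+o(1/s),\quad t''=\frac{t}{1+st}+o(1/s).
\end{equation}

Take $T=\delta/s$ with $\delta\le\delta_1$, and let $s$ be small in terms of $\delta$. By \eqref{eq:shear} and Remez, $k-1$ has operator norm $O(\delta)$ for $\|\cdot\|_T$. So $\zeta=\log k$ differs from $k-1$ by $O(\delta^2)$ in this norm. Apply \eqref{eq:shear} to $\xi$, at a time $t\in[T/2,T]$. We get
\[
(\Ad(u_{t'})\zeta)\,\xi=st\,\bh\xi+O(\delta^2).
\]
Here $\Ad(u_{t'})\zeta\in\zeta+[\bu,\fg]$, and $\zeta\to0$ as $s\to0$. Thus $\bh$ is within $O(\delta)$ of $[\bu,\fg]+\R\bu$. Let $\delta\to0$. Since $[\bh,\bu]=2\bu$, we conclude that $\bh\in[\bu,\fg]$. Morozov's lemma \cite[Ch.~III, \S11]{J} states that these two conditions allow $(\bu,\bh)$ to be completed to a triple.

Project $\Ad(u_tk)\bu$ to the isotypic component of $\fg$ with highest weight $2$. The result is a polynomial in $st$ of degree at most two. By \eqref{eq:shear} with $T=\delta_1/s$, its coefficients tend to those of $(1+st)^2\bu$. This gives (B2).
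\end{proof}

\subsection{Tightness}

\begin{Proposition}\label{prop:tight}
The laws of the functions $\alpha_\lambda$, $\lambda\ge1$, are tight. Consequently, so are the laws of $\sigma(\cdot,t)$, $t\in\R$.
\end{Proposition}

\begin{proof}
Take $\cK$ as in Lemma~\ref{lem:opposite} and fix a small $\epsilon>0$. Put
\[
E_P=\{x\in\cK\cap\Sa(\lambda)^{-1}\cK:P\le|\alpha_\lambda(x)|<2P\}.
\]
We claim that, for $P$ larger than a constant independent of $\lambda$, there is no pair $x,\Sv_sx\in E_P$ with $P^{\epsilon-1}\le s\le P^{2\epsilon-1}$.

Suppose that there is one, with displacement $k$. Let $k_*$ be the displacement between $\Sa(\lambda)x$ and $\Sv_{s/\lambda^2}\Sa(\lambda)x$. Then
\[
\psi_\lambda(\Sv_sx)=k'\psi_\lambda(x),\qquad k'=A(\lambda)^{-1}k_*A(\lambda).
\]
By \eqref{eq:blocks} and (B1), $|k'|_T\lesssim|k_*|_{\lambda^2T}\lesssim1$ for $1\le T\le1/s$. In particular $k'$ is bounded.

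Put $t_0=\alpha_\lambda(x)$ and $t_1=\alpha_\lambda(\Sv_sx)$. The element $u_{-t_0}k'^{-1}u_{t_1}k$ stabilizes $\psi(x)$. Its norm $|\cdot|_{1/s}$ is $\lesssim(sP)^{2d}\le P^{4d\epsilon}$, which is less than $s^{-\theta}$ when $\epsilon$ is small. By Proposition~\ref{prop:return}, $u_{t_1}k=k'u_{t_0}$. So $\Ad(u_{t_1}k)\bu=\Ad(k')\bu$ is bounded. By (B2) its norm is $\gtrsim P^{2\epsilon}$, a contradiction.

Hence $E_P$ meets each $\Sv$-segment of length $P^{2\epsilon-1}$ in a set of diameter at most $P^{\epsilon-1}$. Therefore $\mu(E_P)\le P^{-\epsilon}$. Summing over dyadic values gives
\[
\mu\{|\alpha_\lambda|\ge P\}\le2\mu(X\smallsetminus\cK)+O(P^{-\epsilon}),
\]
uniformly in $\lambda$. This is the first assertion. For fixed $t$, the left side of \eqref{eq:renorm} tends to zero in measure as $\lambda\to\infty$. The second assertion follows.
\end{proof}

\section{Proofs of the main results}\label{sec:end}

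\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:sl2}]
Part (A1) is contained in Lemma~\ref{lem:model}. For (A2), compose $\psi$ with the projection to a model flow $Y$. This does not change $\tau$. We show that $\sigma$ is a coboundary.

In the setting of Theorem~\ref{thm:main}, Proposition~\ref{prop:radical} allows us to assume that the radical of $G_1$ lies in $\cG$. If $\Su_S=0$, then $G_1$ equals its radical by \eqref{eq:erg}. Then $\psi$ takes almost all of $X$ into one $N(U)$-orbit. This is impossible, since such orbits are null in $Y$.

So Proposition~\ref{prop:tight} applies in the setting of both theorems. A real cocycle over an ergodic probability preserving flow whose laws are tight is a coboundary \cite{MS}.

Undoing the normalization of speed, we have $\tau(x,t)=vt+w(x)-w(\Su_tx)$ for the original map $\psi$. So $\phi=u^{(2)}_{w}\psi$ intertwines $\Su_t$ with $u^{(2)}_{vt}$. The measure $\phi_*\mu$ is invariant and vanishes on invariant $m_2$-null sets. It is therefore absolutely continuous, and it equals $m_2$ by ergodicity.
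\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:class} and~\ref{cor:EM}]
Suppose that two unipotent flows are Kakutani equivalent and that one generator is not split. Take that flow as the target. The map $\phi$ of (A2) induces the same bijection between orbits as $\psi$, and it is bijective on each orbit. So it is an isomorphism, and it is affine by \cite{W}. This gives $\Phi$ and $C$. In particular, the other flow cannot be a linear flow on a torus, so a non-split flow is not loosely Kronecker. The converse statements follow from (A1) and the definitions.

The two flows in Corollary~\ref{cor:EM} are ergodic by \cite{BM}, since the group is perfect and they project to the horocycle flow. Neither generator is split. The element $\bu''$ lies in an $\fsl$-subalgebra and $\bu'$ does not, so no automorphism takes one to a multiple of the other.
\end{proof}

\begin{thebibliography}{ORW}
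\bibitem[AFR]{AFR} M. Artigiani, L. Flaminio and D. Ravotti, \emph{On rigidity properties of time-changes of unipotent flows}, arXiv:2209.01253.
\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.
\bibitem[BM]{BM} J. Brezin and C. C. Moore, \emph{Flows on homogeneous spaces: a new look}, Amer. J. Math. \textbf{103} (1981), 571--613.
\bibitem[BG]{BG} Yu. A. Brudnyi and M. I. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. \textbf{7} (1973), 345--356.
\bibitem[EM]{EM} N. D. Elkies and C. T. McMullen, \emph{Gaps in $\sqrt n$ mod $1$ and ergodic theory}, Duke Math. J. \textbf{123} (2004), 95--139.
\bibitem[J]{J} N. Jacobson, \emph{Lie algebras}, Dover, 1979.
\bibitem[KVW]{KVW} A. Kanigowski, K. Vinhage and D. Wei, \emph{Kakutani equivalence of unipotent flows}, Duke Math. J. \textbf{170} (2021), 1517--1583.
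\bibitem[K]{K} A. B. Katok, \emph{Monotone equivalence in ergodic theory}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{41} (1977), 104--157.
\bibitem[KM]{KM} D. Y. Kleinbock and G. A. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. \textbf{148} (1998), 339--360.
\bibitem[LW1]{LW1} E. Lindenstrauss and D. Wei, \emph{Time change for unipotent flows and rigidity}, Math. Res. Rep. \textbf{4} (2023), 11--22.
\bibitem[LW2]{LW2} E. Lindenstrauss and D. Wei, \emph{Time change rigidity for unipotent flows}, arXiv:2502.08081.
\bibitem[M]{M} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem[MS]{MS} C. C. Moore and K. Schmidt, \emph{Coboundaries and homomorphisms for non-singular actions and a problem of H. Helson}, Proc. London Math. Soc. \textbf{40} (1980), 443--475.
\bibitem[NW]{NW} H.-H. Nguyen and D. Wei, \emph{Rigidity of time changes of $\fsl$-induced unipotent flows on finite volume quotients}, arXiv:2611.15182.
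\bibitem[ORW]{ORW} D. S. Ornstein, D. J. Rudolph and B. Weiss, \emph{Equivalence of measure preserving transformations}, Mem. Amer. Math. Soc. \textbf{37} (1982), no. 262.
\bibitem[Rag]{Rag} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.
\bibitem[R78]{R78} M. Ratner, \emph{Horocycle flows are loosely Bernoulli}, Israel J. Math. \textbf{31} (1978), 122--132.
\bibitem[R79]{R79} M. Ratner, \emph{The Cartesian square of the horocycle flow is not loosely Bernoulli}, Israel J. Math. \textbf{34} (1979), 72--96.
\bibitem[R82]{R82} M. Ratner, \emph{Rigidity of horocycle flows}, Ann. of Math. \textbf{115} (1982), 597--614.
\bibitem[R86]{R86} M. Ratner, \emph{Rigidity of time changes for horocycle flows}, Acta Math. \textbf{156} (1986), 1--32.
\bibitem[T]{T} S. Tang, \emph{New time-changes of unipotent flows on quotients of Lorentz groups}, J. Mod. Dyn. \textbf{18} (2022), 13--67.
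\bibitem[W]{W} D. Witte, \emph{Zero-entropy affine maps on homogeneous spaces}, Amer. J. Math. \textbf{109} (1987), 927--961.
\end{thebibliography}
\end{document}
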